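\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\data}{\mathsf{data}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\mo}{mo}

\title[Sharp global $L^q$ estimates in Lipschitz domains]{Sharp global $L^q$ estimates for local and nonlocal $p$-Laplacian type equations with BMO coefficients in Lipschitz domains}
\author{Claude}
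\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for $p$-Laplacian type equations of order $s\in(0,1]$, $1<p<\infty$, with divergence data and coefficients of small BMO seminorm, in bounded Lipschitz domains with an arbitrary Lipschitz constant. Let $q>p$. For $s=1$, we prove that the global $W^{1,q}$ estimate holds in all such domains if and only if $q\le\max\{p+1,\frac{np}{n-1}\}$. For $s<t<\min\{1,\frac{sp}{p-1}\}$, the global $W^{t,q}$ estimate holds in all such domains if and only if $t\le\max\{\frac{sp+1}{q},\,s-\frac{n-1}{p}+\frac nq\}$. This extends to $p\ne2$ the sharp upper integrability threshold of Jerison and Kenig.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview and main results.}
This paper is concerned with the Dirichlet problem
\begin{equation}\label{main}
(-\Delta_p)^s_Au=\ddiv_s\big(|F|^{p-2}F\big)\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^n\setminus\Omega,
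\end{equation}
where $n\ge2$, $1<p<\infty$, $0<s\le1$ and $\Omega\subset\R^n$ is a bounded Lipschitz domain. In order to treat the nonlocal and the local case together, we set
\[
\begin{array}{llll}
X=\R^n\times\R^n,& d\mu=\dfrac{dx\,dy}{|x-y|^n},& d_su=\dfrac{u(x)-u(y)}{|x-y|^s}&\text{if }s<1,\\[3mm]
X=\R^n,& d\mu=dx,& d_su=\nabla u&\text{if }s=1.
\end{array}
\]
With $J(\xi)=|\xi|^{p-2}\xi$, the two sides of \eqref{main} are defined by
\[
\langle(-\Delta_p)^s_Au,\varphi\rangle=\int_XA\,J(d_su)\cdot d_s\varphi\,d\mu,\qquad
\langle\ddiv_sJ(F),\varphi\rangle=\int_XJ(F)\cdot d_s\varphi\,d\mu .
\]
The coefficient $A:X\to[\Lambda^{-1},\Lambda]$ is measurable, and symmetric if $s<1$. We omit it when $A\equiv1$. The datum $F$ is defined on $X$, and is scalar if $s<1$ and $\R^n$-valued if $s=1$. Thus \eqref{main} is the Euler--Lagrange equation of $v\mapsto\int_X\frac1pA|d_sv|^p-J(F)\cdot d_sv\,d\mu$.

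We call a pair $(\sigma,q)$ \emph{admissible} if $q\in(p,\infty)$ and
\begin{equation}\label{adm}
0<\sigma<\min\Big\{\frac s{p-1},1-s\Big\}\quad\text{if }s<1,\qquad\sigma=0\quad\text{if }s=1 .
\end{equation}
Throughout, $t=s+\sigma$, and
\[
\|F\|_{\sigma,q}^q=\int_{\R^n}\int_{\R^n}|F(x,y)|^q\frac{dx\,dy}{|x-y|^{n+\sigma q}}\quad\text{if }s<1,\qquad \|F\|_{0,q}=\|F\|_{L^q(\R^n)}\quad\text{if }s=1.
\]
In both cases $\|d_su\|_{\sigma,q}=[u]_{W^{t,q}(\R^n)}$. Our goal is to find all admissible pairs for which the implication
\begin{equation}\label{impl}
\|F\|_{\sigma,q}<\infty\quad\Longrightarrow\quad u\in W^{t,q}(\R^n)
\end{equation}
is valid in every bounded Lipschitz domain.

The question goes back to the Laplacian. Jerison and Kenig \cite{JK} proved that, for $s=1$, $p=2$ and $A\equiv1$, \eqref{impl} holds for $q<3+\varepsilon$ if $n\ge3$ and for $q<4+\varepsilon$ if $n=2$, where $\varepsilon>0$ depends on the domain. They also showed that $3$ and $4$ cannot be increased. Shen \cite{Sh} extended this to VMO coefficients. For $p\neq2$, every $q>p$ is allowed in the interior \cite{Iw,DM,CP,KZ}, and also up to the boundary when the domain is sufficiently flat \cite{BWZ}. Without flatness one has the self-improvement $q<p+\varepsilon$ of Gehring type \cite{KK}. For constant coefficients there are also Savar\'e's Besov estimates in the $L^p$ scale \cite{Sa}, and the boundary estimates of Lewis and Nystr\"om \cite{LN} for positive $p$-harmonic functions. To our knowledge, the sharp range of $q$ was not known for any $p\ne2$.

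We turn to the nonlocal literature. Interior estimates with a gain of differentiability under a small BMO assumption were proved by Nowak \cite{No} for $p=2$. For $p\ge2$ they are due to Diening and Nowak \cite{DN} for non-divergence data, and to Byun and Kim \cite{BK} for divergence data in the range \eqref{adm}. Sen and Sk \cite{SS} recently treated non-divergence data for $p<2$. Boundary results under smoothness or flatness assumptions on $\partial\Omega$ are given in \cite{BKK,BKS}. In general Lipschitz domains, Besov estimates in the $L^p$ scale were obtained in \cite{BN,BLN}. For the linear operator $(-\Delta)^s$, Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR} proved an analogue of Dahlberg's theorem. The closest result to ours is that of Ma and Yang \cite{MY}, who obtained optimal $W^{t,q}$ estimates for $(-\Delta)^s$ with Lebesgue data, for $s\le t<\min\{2s,s+\frac12\}$. We claim nothing new for $p=2$ and $A\equiv1$. The point here is the nonlinear case, in which Green functions, duality and interpolation of linear operators are not available.

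Our setting, including the BMO condition at the diagonal, follows \cite{BK}. There, following the dual pairs of \cite{KMS}, extra differentiability is treated as a weight in an integral. The coefficient is frozen only at the diagonal, and the equation is asked to give closeness to the frozen solution only at the lowest order. Closeness in the stronger norm is then recovered by interpolation. The argument of \cite{BK} needs a pointwise bound for the higher order fractional gradient of the frozen solution, and this bound is false near a Lipschitz boundary. We also compare with a frozen solution, but use an $L^q$ bound on boundary layers, which is obtained by interpolation. One endpoint is an $L^p$ estimate of Rellich type, proved by a variant of the translation method of \cite{Sa}. The other is an $L^\infty$ estimate with an exponent strictly above a universal value. We interpolate one scale at a time. This lets us replace the level sets and the bootstrap of \cite{BK} with a summation over scales, and it also covers $p<2$ and $s=1$.

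We now state our assumptions precisely. An \emph{$M$-graph domain}, $M\ge1$, is a set $G=\{x_n>\psi(x')\}$, where $\psi:\R^{n-1}\to\R$ is $M$-Lipschitz and $\psi(0)=0$.

\begin{defn*}
We say that $\Omega$ is $(M,R)$-Lipschitz if for each $x_0\in\partial\Omega$, after a rigid motion taking $x_0$ to $0$, we have $\Omega\cap B_R=G\cap B_R$ for some $M$-graph domain $G$. A weak solution to \eqref{main} is a function $u\in W^{s,p}(\R^n)$ which vanishes a.e.\ outside $\Omega$ and satisfies the equation for all test functions in $C_c^\infty(\Omega)$.
\end{defn*}

\begin{defn*}
For a ball $B\subset\R^n$, let $\mo(A;B)$ be the mean oscillation of $A$, with respect to Lebesgue measure, over $B\times B$ if $s<1$ and over $B$ if $s=1$. We say that $A$ is $(\delta,R)$-vanishing at the diagonal if $\mo(A;B_r(x))\le\delta$ for all $x\in\overline\Omega$ and $r\le R$.
\end{defn*}

The threshold is given by
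\begin{equation}\label{tstar}
t_*(q)=\max\Big\{\frac{sp+1}q,\ s-\frac{n-1}p+\frac nq\Big\}=\frac{sp+1}q+\beta_0\Big(1-\frac pq\Big),\qquad\beta_0=\max\Big\{0,s-\frac{n-1}p\Big\}.
\end{equation}

\begin{thm}\label{thm1}
There is $\varepsilon_0=\varepsilon_0(n,s,p,M)>0$ with the following property. Let $(\sigma,q)$ be admissible with
\begin{equation}\label{range}
s+\sigma<t_*(q)+\varepsilon_0\Big(1-\frac pq\Big).
\end{equation}
Then there is $\delta=\delta(n,s,p,\Lambda,M,\sigma,q)>0$ such that, if $\Omega$ is $(M,R)$-Lipschitz, $A$ is $(\delta,R)$-vanishing at the diagonal and $\|F\|_{\sigma,q}<\infty$, the weak solution to \eqref{main} belongs to $W^{s+\sigma,q}(\R^n)$ and
\begin{equation}\label{goal}
\|d_su\|_{\sigma,q}\le c\,\|F\|_{\sigma,q},\qquad c=c(n,s,p,\Lambda,M,\sigma,q,R,\diam\Omega).
\end{equation}
\end{thm}

\begin{thm}\label{thm2}
Let $(\sigma,q)$ be admissible with $s+\sigma>t_*(q)$. Then there is a bounded Lipschitz domain $\Omega$ such that the weak solution to $(-\Delta_p)^su=1$ in $\Omega$, $u=0$ in $\R^n\setminus\Omega$, does not belong to $W^{s+\sigma,q}(\R^n)$.
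\end{thm}

As shown in Subsection \ref{ss12}, the right-hand side $1$ can be written as $\ddiv_sJ(F)$ with $\|F\|_{\sigma,q}<\infty$. The two theorems therefore give a complete answer.

\begin{cor}
For an admissible pair, \eqref{impl} holds for all bounded Lipschitz domains and all VMO coefficients if and only if $s+\sigma\le t_*(q)$. For $s=1$ this condition reads
\[
q\le\max\Big\{p+1,\frac{np}{n-1}\Big\}.
\]
\end{cor}

\begin{rmk}
For $s=1$ and $p=2$ we recover the exponents $3$ and $4$ of \cite{JK}. For $s<1$, some gain of differentiability is available in all Lipschitz domains exactly when $q<\max\{p+\frac1s,\frac{np}{n-1}\}$. The range $q<p$, and the range $t\ge1$ for $s<1$, are not considered here. The $p$-Laplace system is discussed in Remark \ref{sys}.
\end{rmk}

\subsection{Consequences for non-divergence data.}\label{ss12}
Let $a=s-\sigma(p-1)\in(0,s]$ and let $\ell$ be the exponent conjugate to $\frac q{p-1}$. Suppose that
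\[
|\langle g,\varphi\rangle|\le C_g[\varphi]_{W^{a,\ell}(\R^n)}\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
By the Hahn--Banach theorem, $\langle g,\varphi\rangle=\int_XH\cdot d_a\varphi\,d\mu$ with $\|H\|_{L^{q/(p-1)}(\mu)}\le C_g$. Define $F$ by $J(F)=|x-y|^{\sigma(p-1)}H$ if $s<1$, and by $J(F)=H$ if $s=1$. Then $g=\ddiv_sJ(F)$ in $\Omega$ and $\|F\|_{\sigma,q}^{p-1}\le C_g$.

By Poincar\'e's inequality this applies to every $g\in L^\infty(\Omega)$. By Sobolev's inequality it applies to $g\in L^{\mathsf m}(\Omega)$ when $\frac1{\mathsf m}=\frac{p-1}q+\frac an<1$. In the latter case, under the assumptions of Theorem \ref{thm1}, the solution of $(-\Delta_p)^s_Au=g$ with zero exterior data satisfies
\[
[u]_{W^{t,q}(\R^n)}\le c\,\|g\|_{L^{\mathsf m}(\Omega)}^{1/(p-1)}.
\]

\subsection{Plan of the paper.}
Section \ref{s2} collects notation, known estimates and three auxiliary lemmas. In Section \ref{s3} we study the frozen problem at the boundary and prove the comparison estimates. Section \ref{s4} controls the solution on boundary layers. Theorem \ref{thm1} is proved in Section \ref{s5}, and Theorem \ref{thm2} in Section \ref{s6}.

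\section{Preliminaries and Notations}\label{s2}
We write $\data=(n,s,p,\Lambda,M,\sigma,q)$. Unless stated otherwise, the constants $c$ and those implicit in $\lesssim$ and $\approx$ depend only on $\data$. We fix a number $\gamma$ with
\[
t<\gamma<\min\Big\{1,\frac{sp}{p-1}\Big\}\quad\text{if }s<1,\qquad\gamma=2\quad\text{if }s=1,
\]
and use the following notation.
\begin{enumerate}
\item $[w]_{s,p}=\|d_sw\|_{L^p(\mu)}$, $p'=\frac p{p-1}$ and $S_\rho(U)=\{x\in\R^n:\dist(x,\partial U)<\rho\}$.
\item $m(w;x,r)=\big(\fint_{B_r(x)}|w|^p\big)^{1/p}$ and $\omega(w;x,r)=m\big(w-(w)_{B_r(x)};x,r\big)$.
\item $\cE(w;x,r)=\sum_{j\ge0}2^{-j\gamma}m(w;x,2^jr)$.
\item $T(w;x,r)^{p-1}$ equals $\displaystyle\int_{\R^n}\frac{r^{sp}|w(y)|^{p-1}}{(r+|y-x|)^{n+sp}}\,dy$ if $s<1$, and $\displaystyle\fint_{B_r(x)}|w|^{p-1}$ if $s=1$.
\end{enumerate}
For $s<1$ we have $T(w;x,r)\approx T(w;x',r')$ whenever $r\approx r'$ and $|x-x'|\lesssim r$. Suppose that $\cE(w;0,1)\le1$. Splitting into dyadic annuli, we see that for $\rho\ge1$,
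\begin{equation}\label{growth}
m(w;0,\rho)+T(w;0,\rho)\lesssim\rho^\gamma,\qquad\text{and}\qquad\int_{|y|>\rho}\frac{|w|^{p-1}}{|y|^{n+sp}}\,dy\lesssim\rho^{\gamma(p-1)-sp}\quad\text{if }s<1 .
\end{equation}

Local solutions in an open set $U$ are always assumed to lie in $W^{s,p}_{\rm loc}(U)$ and to have finite $T$. The words \emph{harmonic}, \emph{subsolution} and \emph{supersolution} refer to the operator $(-\Delta_p)^s$.

Let $G$ be an $M$-graph domain or $G=\R^n$. We denote by $\cH(G,r)$ the class of $v\in W^{s,p}_{\rm loc}(B_r)$ which vanish a.e.\ in $B_r\setminus G$ and are harmonic in $G\cap B_r$. Every $\varphi\in W^{s,p}(\R^n)$ which has compact support in $B_r$ and vanishes a.e.\ outside $G$ may be used as a test function, as one sees by translating it in the direction $e_n$ and mollifying. Testing with $\varphi\min\{v_\pm/\epsilon,1\}$ and letting $\epsilon\to0$ gives the standard fact that $v_+$ and $v_-$ are subsolutions in all of $B_r$. We also use the comparison principle, which follows by testing with the positive part of the difference, and the continuity of harmonic functions.

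The next two lemmas record known results.

\begin{lem}\label{known}
Let $G$ be an $M$-graph domain or $\R^n$.
\begin{enumerate}
\item Let $w\in W^{s,p}_{\rm loc}(B_r)$ vanish in $B_r\setminus G$ and solve $(-\Delta_p)^s_Aw=g$ in $G\cap B_r$, where $|\langle g,\varphi\rangle|\le\mathsf d^{p-1}r^{n/p'}[\varphi]_{s,p}$ for $\varphi\in C_c^\infty(B_r)$. Then
\[
r^{s-\frac np}[w]_{W^{s,p}(B_{r/2})}\lesssim m(w;0,r)+T(w;0,r)+r^s\mathsf d .
\]
The same holds with $\mathsf d=0$ for nonnegative subsolutions in $B_r$.
\item If $w\ge0$ is a subsolution in $B_r$, or if $w\in\cH(G,r)$, then $\sup_{B_{r/2}}|w|\lesssim T(w;0,r)$.
\item If $s<1$ and $w$ is harmonic in $B_1$, then $\operatorname{osc}_{B_\rho}w\lesssim\rho^\gamma T(w;0,1)$ for $\rho\le\frac12$.
\item Let $sp\le n-1$ and $G\neq\R^n$. There is $\beta=\beta(n,s,p,M)>0$ such that $\sup_{B_\rho}|w|\lesssim\rho^\beta T(w;0,1)$ for $w\in\cH(G,1)$ and $\rho\le\frac12$.
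\item Let $s<1$ and let $B$ be a ball of radius $\frac18$. The solution $\xi_B$ of $(-\Delta_p)^s\xi_B=1$ in $B$, $\xi_B=0$ outside $B$, satisfies $\dist(x,\partial B)^s\lesssim\xi_B(x)\lesssim1$ in $B$.
\end{enumerate}
\end{lem}

For $s=1$ these facts are classical \cite{HKM}. Let $s<1$. Part (1) is the Caccioppoli inequality \cite{DKP}, with the term containing $g$ absorbed by Young's inequality. Part (2) is proved in \cite{DKP,Co} with $m+T$ on the right-hand side. The term $m$ is removed by the usual iteration over concentric balls, using $\int_B|w|^p\le\sup_B|w|\int_B|w|^{p-1}$. Part (3) follows from (1), (2) and the H\"older estimates of \cite{BLS} for $p\ge2$ and of \cite{GL} for $p<2$. Part (4) is the boundary H\"older estimate under a measure density condition on the complement \cite{KKP}, combined with (2). For (5), see \cite{IMS} and the Hopf lemma in \cite{DQ}.

\begin{lem}\label{known1}
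Let $s=1$.
\begin{enumerate}
\item {\rm(\cite{KZ,BWZ}, combined with Lemma \ref{known}(1))} There is $\delta=\delta(n,p,\Lambda,q)>0$ such that, if $A$ is $(\delta,R)$-vanishing, $u$ solves \eqref{main}, $B_{2r}(x)\subset\Omega$ and $2r\le R$, then
\[
\fint_{B_{r/2}(x)}|\nabla u|^q\lesssim r^{-q}m(u;x,2r)^q+\fint_{B_{2r}(x)}|F|^q .
\]
\item {\rm(\cite[Theorem A]{ALV})} Let $p>n-1$ and $\alpha\in(0,\pi)$. In the cone $\mathcal C_\alpha=\{x_n>|x|\cos\alpha\}$ there is a positive $p$-harmonic function $U_\alpha$ which vanishes continuously on $\partial\mathcal C_\alpha$ and is homogeneous of degree $\lambda(\alpha)$. Moreover, $\lambda(\alpha)-\beta_0\approx(\pi-\alpha)^{\frac{p+1-n}{p-1}}$ as $\alpha\to\pi$.
\end{enumerate}
\end{lem}

We next prove a lower bound which combines a Hopf estimate with a weak Harnack inequality. The device of adding the exterior values to a barrier is well known; see for instance \cite{IMS}.

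\begin{lem}\label{lower}
Let $s<1$, and let $w\ge0$ in $\R^n$ be a supersolution in $B_r(y)$. Then, for a.e.\ $x\in B_r(y)$,
\[
w(x)\gtrsim T(w;y,r)\Big(\frac{\dist(x,\partial B_r(y))}r\Big)^s .
\]
\end{lem}
\begin{proof}
We may take $B_r(y)=B_1$. For a ball $B\Subset B_1$ of radius $\frac18$, put
\[
H(B)^{p-1}=\int_{\R^n\setminus2B}\frac{w(z)^{p-1}}{(1+|z|)^{n+sp}}\,dz,\qquad W=\lambda\xi_B+w\chi_{\R^n\setminus2B}.
\]
For $a,b\ge0$ we have $J(a-b)-J(a)\le a^{p-1}-(b/2)^{p-1}$, as one checks separately for $b\ge2a$ and $b<2a$. Hence, weakly in $B$,
\[
(-\Delta_p)^sW=\lambda^{p-1}+2\int_{\R^n\setminus2B}\frac{J(\lambda\xi_B(x)-w(z))-J(\lambda\xi_B(x))}{|x-z|^{n+sp}}\,dz\le c\lambda^{p-1}-c^{-1}H(B)^{p-1}.
\]
The right-hand side vanishes for some $\lambda\approx H(B)$. Since $W\le w$ outside $B$, comparison gives $w\gtrsim H(B)\xi_B$ in $B$.

Let $B^\pm=B_{1/8}(\pm\frac12e_n)$ and $T=T(w;0,1)$. The balls $2B^\pm$ are disjoint, so one of $H(B^\pm)$ is $\gtrsim T$. Thus $w\gtrsim T$ on one of the balls $\frac12B^\pm$, and by a second application on the other one as well. For any $B$ as above, $2B$ misses one of the balls $\frac12B^\pm$, so $H(B)\gtrsim T$. Finally, each $x\in B_1$ lies in such a ball $B$ with $\dist(x,\partial B)\ge\frac1{16}(1-|x|)$, and Lemma \ref{known}(5) concludes the proof.
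\end{proof}

To localize the datum, we set $\cD(x,r)=m(F;x,r)$ if $s=1$. If $s<1$, we fix $0<\nu<\min\{\sigma,\frac s{p-1}-\sigma\}$, write $\kappa(\rho)=\min\{\rho,\rho^{-1}\}^\nu$ and $\tilde F(y,z)=|F(y,z)|+|F(z,y)|$, and set
\[
\cD(x,r)^q=r^{\sigma q-n}\int_{B_r(x)}\int_{\R^n}\tilde F(y,z)^q\,\kappa\Big(\frac{|y-z|}r\Big)^q\frac{dz\,dy}{|y-z|^{n+\sigma q}} .
\]
In both cases $\cD(x,r)\lesssim\cD(x',2r)$ if $|x-x'|\le r$, and $\cD(x,r)\lesssim r^{\sigma-n/q}\|F\|_{\sigma,q}$.

\begin{lem}\label{datum}
For $\varphi\in C_c^\infty(B_r(x))$ we have
\begin{equation}\label{dual}
|\langle\ddiv_sJ(F),\varphi\rangle|\lesssim\cD(x,r)^{p-1}r^{n/p'}[\varphi]_{s,p}.
\end{equation}
If $s<1$, then also
\begin{equation}\label{Dsum}
\sum_{k\in\Z}2^{k\sigma q}\|\cD(\cdot,2^{-k})\|_{L^q(\R^n)}^q\lesssim\|F\|_{\sigma,q}^q .
\end{equation}
\end{lem}
\begin{proof}
For $s=1$, \eqref{dual} is H\"older's inequality. Let $s<1$. Estimate \eqref{Dsum} follows from Fubini's theorem, since $\sum_k\kappa(2^k\rho)^q\lesssim1$ for all $\rho>0$.

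For \eqref{dual}, we scale to $B_r(x)=B_1$ and write $\rho=|y-z|$. Choose $0<\nu'<s-(\sigma+\nu)(p-1)$ and put $h=\max\{1,\rho\}^{s-\nu'}$. The left-hand side of \eqref{dual} is at most a constant times
\[
\int_{B_1\times\R^n}\big(\tilde F\kappa\rho^{-\sigma}\big)^{p-1}\cdot\big(h|d_s\varphi|\big)\cdot\frac{(\rho^\sigma/\kappa)^{p-1}}h\,d\mu .
\]
The first factor has norm $\cD(0,1)^{p-1}$ in $L^{q/(p-1)}(B_1\times\R^n,\mu)$. The second has $L^p$ norm $\lesssim[\varphi]_{s,p}+\|\varphi\|_{L^p}\lesssim[\varphi]_{s,p}$, because $\varphi(z)=0$ when $\rho>2$. The third is a positive power of $\rho$ for $\rho<1$ and a negative power for $\rho>1$, so it lies in every Lebesgue space. As $\frac{p-1}q+\frac1p<1$, H\"older's inequality gives \eqref{dual}.
\end{proof}

By \eqref{dual} and the direct method, \eqref{main} has a unique weak solution. Testing with $u$ gives
\begin{equation}\label{energy}
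\|u\|_{L^p(\R^n)}\le c(\data,\diam\Omega)\,\|F\|_{\sigma,q}.
\end{equation}

The last tool of this section is an iteration lemma.

\begin{lem}\label{tech}
Let $a_k,f_k\in[0,\infty)$ for $k\in\Z$, and let $\alpha>0$, $l\ge1$ and $0\le\eta\le\frac12(1-2^{-\alpha})$. If
\[
a_{k+l}\le\eta\sum_{j\ge0}2^{-j\alpha}a_{k-j}+f_k\qquad\text{for all }k\ge k_0,
\]
then $\|a\|_{\ell^q(\Z)}\le2\|a\|_{\ell^q(k<k_0+l)}+2\|f\|_{\ell^q(k\ge k_0)}$.
\end{lem}
\begin{proof}
We may assume that the right-hand side is finite. Then $A_K=\|a\|_{\ell^q(k\le K+l)}$ is finite for each $K\ge k_0$. Minkowski's inequality gives $A_K\le\|a\|_{\ell^q(k<k_0+l)}+\frac12A_K+\|f\|_{\ell^q(k\ge k_0)}$. Let $K\to\infty$.
\end{proof}

\section{Comparison estimates}\label{s3}
Before comparing $u$ with a solution of the frozen problem, we need two boundary estimates for the latter. The first is of Rellich type. It says that, in the $L^p$ average, a harmonic function decays at a Lipschitz boundary as fast as it does at a flat one.

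\begin{lem}\label{rellich}
Let $G$ be an $M$-graph domain and $v\in\cH(G,16r)$. Then for every $\rho>0$,
\[
\int_{S_\rho(G)\cap B_r}|v|^p\,dx\lesssim\rho^{sp+1}r^{n-1-sp}\,T(v;0,16r)^p .
\]
\end{lem}
\begin{proof}
By scaling, let $r=1$ and $T(v;0,16)\le1$. Lemma \ref{known}(1),(2) gives
\begin{equation}\label{vb}
\sup_{B_8}|v|+[v]_{W^{s,p}(B_4)}\lesssim1 .
\end{equation}
We may therefore assume that $h=(1+M)\rho$ is small.

Fix $\eta\in C_c^\infty(B_3)$ with $0\le\eta\le1$ and $\eta=1$ on $B_2$. The map $\Phi(x)=x-h\eta(x)e_n$ is a diffeomorphism of $\R^n$ which equals the identity outside $B_3$ and maps $B_3\setminus G$ into itself. Put $v_h=v\circ\Phi$. Then $v_h-v$ is an admissible test function. By convexity,
\[
\mathcal R:=|d_sv_h|^p-|d_sv|^p-pJ(d_sv)\cdot(d_sv_h-d_sv)\ge0,
\]
and by the equation,
\[
\int_X\mathcal R\,d\mu=\int_X\big(|d_sv_h|^p-|d_sv|^p\big)\,d\mu=:I .
\]
These integrals converge absolutely, by \eqref{vb} and the finiteness of $T$.

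\noindent\textbf{Upper bound for $I$.} Let $\Psi=\Phi^{-1}$, so that $\|\nabla\Psi-\mathrm{Id}\|_{L^\infty}\lesssim h$. If $s=1$, a change of variables and \eqref{vb} give $I\lesssim h$. If $s<1$, we have
\begin{equation}\label{kern}
\frac{\det\nabla\Psi(x)\det\nabla\Psi(y)}{|\Psi(x)-\Psi(y)|^{n+sp}}=\frac{1+O(h)}{|x-y|^{n+sp}} .
\end{equation}
The integrand of $I$ vanishes when both points lie outside $B_3$. So $I=I_1+2I_2$, where $I_1$ is the integral over $B_4\times B_4$ and $I_2$ is the integral over $B_3\times(\R^n\setminus B_4)$. Changing variables and using \eqref{kern}, we get $|I_1|\lesssim h[v]^p_{W^{s,p}(B_4)}\lesssim h$.

For $I_2$, set $g(a,y)=|a-v(y)|^p-|v(y)|^p$. Then $|g(v(x),y)|\lesssim1+|v(y)|^{p-1}$ for $x\in B_3$. Changing variables in $x$ only, we obtain from \eqref{kern} that
\[
|I_2|=\bigg|\int_{\R^n\setminus B_4}\int_{B_3}\frac{g(v_h(x),y)-g(v(x),y)}{|x-y|^{n+sp}}\,dx\,dy\bigg|\lesssim h\int_{\R^n\setminus B_4}\frac{1+|v(y)|^{p-1}}{|y|^{n+sp}}\,dy\lesssim h .
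\]

\noindent\textbf{Lower bound for $I$.} The function $v_h$ vanishes a.e.\ in $V=B_2\cap\{x_n<\psi(x')+h\}$. Wherever $d_sv_h=0$ we have $\mathcal R=(p-1)|d_sv|^p$. Since $\mathcal R\ge0$ everywhere, it follows that
\[
[v]^p_{W^{s,p}(V)}\lesssim I\lesssim h .
\]
The set $S_\rho(G)\cap G\cap B_1$ is contained in $\Sigma=B_1\cap\{0<x_n-\psi(x')<h\}$. If $s=1$, Poincar\'e's inequality on vertical segments gives $\int_\Sigma|v|^p\le h^p\int_V|\nabla v|^p$. If $s<1$ and $x\in\Sigma$, the set $B_{2h}(x)\setminus G$ lies in $V$, has measure $\gtrsim h^n$, and $v$ vanishes on it. Hence $\int_\Sigma|v|^p\lesssim h^{sp}[v]^p_{W^{s,p}(V)}$. In both cases $\int_\Sigma|v|^p\lesssim h^{sp+1}$.
\end{proof}

The second estimate is a pointwise one, with an exponent strictly larger than $\beta_0$. We write $\Gamma_M=\{x_n>-M|x'|\}$. This is an $M$-graph domain which contains all the others.

\begin{lem}\label{holder}
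There is $\beta=\beta(n,s,p,M)>\beta_0$ such that, for every $M$-graph domain $G$ and every $v\in\cH(G,1)$,
\[
\sup_{B_\rho}|v|\lesssim\rho^\beta\,T(v;0,1)\qquad\text{for }0<\rho\le\tfrac12 .
\]
\end{lem}
\begin{proof}
For $sp\le n-1$ this is Lemma \ref{known}(4). Let $sp>n-1$ and $T(v;0,1)\le1$, so that $|v|\lesssim1$ in $B_{1/2}$.

If $s=1$, take $\alpha$ so close to $\pi$ that $\overline{\Gamma_M}\setminus\{0\}\subset\mathcal C_\alpha$ and $\lambda(\alpha)>\beta_0$. Comparison in $G\cap B_{1/2}$ gives $|v|\lesssim U_\alpha$, and we take $\beta=\lambda(\alpha)$.

Now let $s<1$. Let $w$ be harmonic in $\Gamma_M\cap B_{1/8}$ and equal to $|v|$ elsewhere. Then $w\in\cH(\Gamma_M,\frac18)$. Since $v_\pm$ are subsolutions, $|v|\le w$. By Lemma \ref{known}(1), $[v]_{W^{s,p}(B_{1/4})}\lesssim1$. Testing the equation for $w$ with $w-|v|$ and using Poincar\'e's inequality, we get $\|w\|_{L^p(B_{1/8})}\lesssim1$, and hence $T(w;0,1)\lesssim1$.

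Let $r\le2^{-7}$, $x\in\Gamma_M\cap B_r$ and $d(x)=\dist(x,\partial\Gamma_M)$. The complement of $\Gamma_M$ is convex. So $x$ lies in a ball of radius $r$ contained in $\Gamma_M\cap B_{3r}$, at distance $d(x)$ from the boundary of that ball. Lemma \ref{lower} yields
\[
w(x)\gtrsim T(w;0,r)\,(d(x)/r)^s .
\]
For $k\ge7$ put $a_k=2^{-k(n-1-sp)}T(w;0,2^{-k})^p$. If $\rho$ is small compared with $2^{-j}$, the part of $\Gamma_M\cap(B_{2^{-j}}\setminus B_{2^{-j-1}})$ where $\frac\rho2<d<\rho$ has measure $\gtrsim2^{-j(n-1)}\rho$. Therefore, for $7\le k\le K$ and all small $\rho$, Lemma \ref{rellich} gives
\[
\rho^{sp+1}\sum_{j=k}^Ka_j\lesssim\int_{S_\rho(\Gamma_M)\cap B_{2^{-k}}}w^p\,dx\lesssim\rho^{sp+1}a_k .
\]
Thus $A_k=\sum_{j\ge k}a_j$ is finite and satisfies $A_k\le c(A_k-A_{k+1})$, with $c=c(n,s,p,M)$. It follows that $a_k\lesssim2^{-kp\epsilon}$ for some $\epsilon=\epsilon(n,s,p,M)>0$. This means $T(w;0,r)\lesssim r^{\beta_0+\epsilon}$, and Lemma \ref{known}(2) completes the proof.
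\end{proof}

From now on we set $\varepsilon_0=\beta-\beta_0$ and
\[
\tau=\frac{sp+1}q+\beta\Big(1-\frac pq\Big).
\]
By \eqref{tstar}, assumption \eqref{range} means exactly that $t<\tau$.

We now compare with the frozen problem. Only closeness in $L^p$ is asserted, and it is obtained by compactness, in the spirit of \cite{CP}.

\begin{lem}\label{comp}
For every $\epsilon>0$ there are $L\in\{2^k:k\ge6\}$ and $\delta>0$, depending only on $\data$ and $\epsilon$, such that the following holds. Let $G$ be an $M$-graph domain or $\R^n$. Let $u\in W^{s,p}_{\rm loc}(B_L)$ vanish in $B_L\setminus G$ and solve $(-\Delta_p)^s_Au=g$ in $G\cap B_L$, with
\[
\cE(u;0,1)\le1,\qquad\mo(A;B_L)\le\delta,\qquad|\langle g,\varphi\rangle|\le\delta[\varphi]_{s,p}\quad\text{for }\varphi\in C_c^\infty(B_L).
\]
Then there are a set $\tilde G$ of the same type as $G$ and a function $v\in\bigcap_{r>0}\cH(\tilde G,r)$ such that
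\[
\cE(v;0,1)\le1,\qquad\|u-v\|_{L^p(B_2)}\le\epsilon,\qquad\partial G\cap B_2\subset S_\epsilon(\tilde G).
\]
\end{lem}
\begin{proof}
Suppose not. Then there are counterexamples $(G_k,A_k,g_k,u_k)$ with $L_k=2^k$ and $\delta_k=L_k^{-2n-1}$. We pass to subsequences without relabeling.

Either $G_k=\R^n=:\tilde G$ for all $k$, or the functions defining $G_k$ converge locally uniformly to one defining an $M$-graph domain $\tilde G$. By the choice of $\delta_k$, the coefficients $A_k$ converge in $L^1_{\rm loc}$ and a.e.\ to a constant $a>0$. By \eqref{growth} and Lemma \ref{known}(1), $u_k$ is eventually bounded in $W^{s,p}(B_\rho)$ for each $\rho$. Hence $u_k\to v$ in $L^p_{\rm loc}(\R^n)$, a.e., and weakly in $W^{s,p}_{\rm loc}(\R^n)$. The limit vanishes a.e.\ outside $\tilde G$, and $\cE(v;0,1)\le1$ by Fatou's lemma.

It remains to show that $v$ is harmonic in $\tilde G$, for then $(\tilde G,v)$ contradicts the choice of $u_k$ for large $k$. Any $\varphi\in C_c^\infty(\tilde G)$ is a test function for $u_k$ when $k$ is large, and $\langle g_k,\varphi\rangle\to0$.

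Let $s<1$. On $B_\rho\times B_\rho$, the functions $J(d_su_k)$ are bounded in $L^{p'}(\mu)$ and converge a.e., so they converge weakly to $J(d_sv)$. Also, $A_kd_s\varphi\to a\,d_s\varphi$ strongly in $L^p(\mu)$. By \eqref{growth}, the integral over the complement of $B_\rho\times B_\rho$ is $O(\rho^{\gamma(p-1)-sp})$, uniformly in $k$, and the same is true for $v$. Letting $k\to\infty$ and then $\rho\to\infty$ gives $\langle(-\Delta_p)^sv,\varphi\rangle=0$.

Let $s=1$. We test with $\zeta(u_k-v)$, where $0\le\zeta\in C_c^\infty(\tilde G)$. Since $A_kJ(\nabla v)\to aJ(\nabla v)$ strongly in $L^{p'}_{\rm loc}$, we get
\[
\int\zeta A_k\big(J(\nabla u_k)-J(\nabla v)\big)\cdot(\nabla u_k-\nabla v)\,dx\to0 .
\]
Thus $\nabla u_k\to\nabla v$ a.e.\ in $\tilde G$, and we pass to the limit as before.
\end{proof}

We now interpolate, and state the outcome in non-scaled form.

\begin{lem}\label{decay}
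For every $\theta\in(0,\frac18]$ there are a power of two $L$ and constants $\delta,c_\theta>0$, depending only on $\data$ and $\theta$, with the following property. Let $\Omega$ be $(M,R)$-Lipschitz, let $A$ be $(\delta,R)$-vanishing at the diagonal, let $u$ solve \eqref{main}, and let $Lr\le R$.
\begin{enumerate}
\item If $x_0\in\partial\Omega$, then
\[
\Big(r^{-n}\int_{S_{\theta r}(\Omega)\cap B_r(x_0)}m(u;x,\theta r)^q\,dx\Big)^{\frac1q}\le c\,\theta^\tau\cE(u;x_0,r)+c_\theta r^s\cD(x_0,Lr).
\]
\item If $s<1$ and $B_{Lr}(x_0)\subset\Omega$, then
\[
\omega(u;x_0,\theta r)\le c\,\theta^\gamma\sum_{j\ge0}2^{-j\gamma}\omega(u;x_0,2^jr)+c_\theta r^s\cD(x_0,Lr).
\]
\end{enumerate}
The constant $c=c(\data)$ does not depend on $\theta$.
\end{lem}
\begin{proof}
Take $L$ and $\delta$ from Lemma \ref{comp} with $\epsilon=\theta^{1+n/p+\tau+\gamma}$.

(1). After a rigid motion, $x_0=0$ and $\Omega\cap B_{Lr}=G\cap B_{Lr}$. Put $\lambda=\cE(u;0,r)+Kr^s\cD(0,Lr)$, which we may assume positive. The function $\tilde u=u(r\,\cdot)/\lambda$ solves the equation with coefficient $A(r\,\cdot)$ and datum $r^sF(r\,\cdot)/\lambda$. By \eqref{dual}, it satisfies the assumptions of Lemma \ref{comp} in the domain $r^{-1}G$, provided that $K=K(\data,\theta)$ is large. Let $\tilde G$ and $v$ be given by that lemma, and let $Y=S_\theta(r^{-1}\Omega)\cap B_1$.

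Each $x\in Y$ lies within $2\theta$ of a point $z_x\in\partial\tilde G\cap B_2$. By \eqref{growth}, $T(v;0,32)+T(v;z_x,1)\lesssim1$. Fubini's theorem with Lemma \ref{rellich}, and Lemma \ref{holder} at the point $z_x$, give respectively
\[
\|m(v;\cdot,\theta)\|^p_{L^p(Y)}\le\int_{S_{3\theta}(\tilde G)\cap B_2}|v|^p\lesssim\theta^{sp+1},\qquad\|m(v;\cdot,\theta)\|_{L^\infty(Y)}\lesssim\theta^\beta .
\]
For the difference we have
\[
\|m(\tilde u-v;\cdot,\theta)\|_{L^p(Y)}\le\epsilon,\qquad\|m(\tilde u-v;\cdot,\theta)\|_{L^\infty(Y)}\lesssim\theta^{-n/p}\epsilon .
\]
We apply the interpolation inequality $\|f\|_{L^q}\le\|f\|_{L^p}^{p/q}\|f\|_{L^\infty}^{1-p/q}$ to both pairs of estimates and obtain
\[
\|m(\tilde u;\cdot,\theta)\|_{L^q(Y)}\lesssim\theta^\tau+\theta^{-n/p}\epsilon\lesssim\theta^\tau .
\]
Scaling back proves (1).

(2). We normalize $u-(u)_{B_r(x_0)}$ in the same way and use Lemma \ref{comp} with $G=\R^n$. By Lemma \ref{known}(3),
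\[
\omega(\tilde u;0,\theta)\lesssim\omega(v;0,\theta)+\theta^{-n/p}\epsilon\lesssim\theta^\gamma .
\]
Telescoping the averages gives $m(u-(u)_{B_r(x_0)};x_0,2^jr)\lesssim\sum_{i\le j}\omega(u;x_0,2^ir)$, where $i\geq0$. Therefore
\[
\cE\big(u-(u)_{B_r(x_0)};x_0,r\big)\lesssim\sum_{j\ge0}2^{-j\gamma}\omega(u;x_0,2^jr),
\]
and (2) follows.
\end{proof}

\section{Coverings of boundary layers}\label{s4}
In this section and the next, $u$ is the weak solution to \eqref{main}, $\Omega$ is $(M,R)$-Lipschitz and $t<\tau$. We abbreviate $S_r=S_r(\Omega)$ and define
\[
N(r)=\|m(u;\cdot,r)\|_{L^q(S_r)},\qquad b_k=2^{kt}N(2^{-k})\quad(k\in\Z).
\]
The following lemma is a discrete form of the Hardy type estimate $u/\dist(\cdot,\partial\Omega)^t\in L^q$.

\begin{lem}\label{layer}
There is $\delta=\delta(\data)>0$ such that, if $A$ is $(\delta,R)$-vanishing at the diagonal, then
\[
\|b\|_{\ell^q(\Z)}\le c(\data,R,\diam\Omega)\,\|F\|_{\sigma,q}.
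\]
\end{lem}
\begin{proof}
\textbf{Step 1. Coarse scales.} Interpolation between $L^p$ and $L^\infty$ gives
\begin{equation}\label{coarse}
\|m(u;\cdot,r)\|_{L^q(\R^n)}\lesssim r^{\frac nq-\frac np}\|u\|_{L^p(\R^n)}.
\end{equation}
So every $b_k$ is finite. By \eqref{energy}, $\|b\|_{\ell^q(k<k_1)}\le c(\data,k_1,\diam\Omega)\|F\|_{\sigma,q}$ for each $k_1\in\Z$.

\noindent\textbf{Step 2. Covering.} Let $\theta=2^{-l}$ with $l\ge3$, and take $L,\delta$ from Lemma \ref{decay}. Let $k_0$ be the least integer with $L2^{-k_0}\le R$, and let $r=2^{-k}$ with $k\ge k_0$. Choose a maximal $\frac r2$-separated set $\{x_i\}\subset\partial\Omega$. The balls $B_r(x_i)$ cover $S_{\theta r}$, while the balls $B_{r/4}(x_i)$ are disjoint and contained in $S_r$. For $x\in B_{r/4}(x_i)$ we have $m(u;x_i,2^jr)\lesssim m(u;x,2^{j+1}r)$, and hence
\[
\sum_ir^nm(u;x_i,2^jr)^q\lesssim N(2^{j+1}r)^q .
\]
We apply Lemma \ref{decay}(1) at each $x_i$ and sum using Minkowski's inequality. This gives
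\[
N(\theta r)\le c\,\theta^\tau\sum_{j\ge0}2^{-j\gamma}N(2^{j+1}r)+c_\theta r^s\Delta_k,\qquad\Delta_k^q=\sum_ir^n\cD(x_i,Lr)^q .
\]
Multiplying by $(\theta r)^{-t}$, we arrive at
\begin{equation}\label{rec}
b_{k+l}\le c\,\theta^{\tau-t}\sum_{j\ge0}2^{-j(\gamma-t)}b_{k-j}+c_\theta2^{k\sigma}\Delta_k\qquad(k\ge k_0),
\end{equation}
where $c$ is independent of $\theta$.

\noindent\textbf{Step 3. Estimate of the datum.} We claim that
\begin{equation}\label{Delta}
\sum_{k\ge k_0}2^{k\sigma q}\Delta_k^q\le c_\theta\|F\|^q_{\sigma,q}.
\end{equation}
If $s<1$, then $\Delta_k\lesssim\|\cD(\cdot,2L2^{-k})\|_{L^q(\R^n)}$, and \eqref{Delta} follows from \eqref{Dsum}.

Let $s=1$. As $\Omega$ is Lipschitz, each $B_{r/4}(x_i)$ contains a ball $B_{i,k}$ of radius $\approx r$ on which $\dist(\cdot,\partial\Omega)\approx r$. The whole family $\{B_{i,k}\}_{i,k}$ therefore has bounded overlap. On $B_{i,k}$ we have $\cD(x_i,Lr)^p\lesssim\mathcal M(|F|^p)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Since $q>p$,
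\[
\sum_{k\ge k_0}\Delta_k^q\lesssim\int_{\R^n}\mathcal M(|F|^p)^{q/p}\,dx\lesssim\|F\|_{L^q(\R^n)}^q .
\]

\noindent\textbf{Step 4. Conclusion.} Since $t<\min\{\tau,\gamma\}$, we can fix $\theta=\theta(\data)$ with $c\,\theta^{\tau-t}\le\frac12(1-2^{t-\gamma})$. This also fixes $L$ and $\delta$. The assertion follows from Lemma \ref{tech}, Step 1, \eqref{rec} and \eqref{Delta}.
\end{proof}

\section{\texorpdfstring{$L^q$}{Lq}-estimate of \texorpdfstring{$d_su$}{dsu}}\label{s5}
We now combine Lemma \ref{layer} with interior estimates. In this section, constants other than $\delta$, $\theta$, $L$ and $c$ may also depend on $R$ and $\diam\Omega$. It suffices to prove \eqref{goal}, since $u$ has compact support and Poincar\'e's inequality then gives $u\in L^q(\R^n)$.

\subsection{The local case.}
\noindent\textbf{Proof of Theorem \ref{thm1} when $s=1$.} Let $\delta$ be small enough for Lemmas \ref{known1}(1) and \ref{layer}. For $x\in\Omega$, put $d(x)=\dist(x,\partial\Omega)$ and $r(x)=c_0d(x)$, where $c_0=\min\{\frac14,\frac R{2\diam\Omega}\}$. We apply Lemma \ref{known1}(1) with $r=r(x)$ and integrate over $x\in\Omega$. Since $d(y)\approx d(x)$ for $y\in B_{2r(x)}(x)$, Fubini's theorem gives
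\[
\int_\Omega|\nabla u|^q\,dx\lesssim\int_\Omega\frac{m(u;x,2r(x))^q}{d(x)^q}\,dx+\int_\Omega|F|^q\,dx .
\]
If $2^{-k-1}\le d(x)<2^{-k}$, then $x\in S_{2^{-k}}$ and $m(u;x,2r(x))\lesssim m(u;x,2^{-k})$. So the first term on the right-hand side is $\lesssim\sum_kb_k^q$, and \eqref{goal} follows from Lemma \ref{layer}. \qed

\begin{rmk}\label{sys}
For $s=1$ and $A\equiv1$, estimate \eqref{goal} also holds for the $p$-Laplace \emph{system}, with $u$ taking values in $\R^N$, in the open range $p<q<\max\{p+1,\frac{np}{n-1}\}$.

Indeed, Lemma \ref{known1}(1) is known for the system \cite{DM,BCDKS}. Lemma \ref{known}(2) holds for $v\in\cH(G,r)$ by Moser's iteration with the test functions $\eta^p\min\{|v|,k\}^\alpha v$. The proofs of Lemmas \ref{known}(1), \ref{rellich} and \ref{comp} are unchanged. Lemma \ref{holder} was used only to bound $\|m(v;\cdot,\theta)\|_{L^\infty(Y)}$ in Lemma \ref{decay}. With $\beta_0$ in place of $\beta$, this bound follows from Lemma \ref{known}(2) if $p\le n-1$, and from Lemma \ref{rellich} if $p>n-1$. The argument therefore runs with $\tau=t_*(q)$.

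By Theorem \ref{thm2} this range is sharp, except possibly for its endpoint, which we do not decide.
\end{rmk}

\subsection{The nonlocal case.}
As in \cite{DN}, we read off differentiability from the decay of mean oscillations.

\noindent\textbf{Proof of Theorem \ref{thm1} when $s<1$.} Define
\[
o_k=2^{kt}\|\omega(u;\cdot,2^{-k})\|_{L^q(\R^n)}\qquad(k\in\Z).
\]
Let $\theta=2^{-l}$ with $l\ge3$, and let $L=2^{l'}$ and $\delta$ be given by Lemma \ref{decay}. We decrease $\delta$ so that Lemma \ref{layer} applies as well. Let $r=2^{-k}$ with $Lr\le R$. Each $x\in\R^n$ falls into one of three cases.
\begin{itemize}
\item If $B_{Lr}(x)\subset\Omega$, we use Lemma \ref{decay}(2).
\item If $x\in S_{Lr}$, then $\omega(u;x,\theta r)\le c_\theta\,m(u;x,Lr)$.
\item Otherwise $B_{Lr}(x)\cap\Omega=\emptyset$, and $\omega(u;x,\theta r)=0$.
\end{itemize}
Taking $L^q$ norms, we obtain
\[
o_{k+l}\le c\,\theta^{\gamma-t}\sum_{j\ge0}2^{-j(\gamma-t)}o_{k-j}+c_\theta\Big(b_{k-l'}+2^{k\sigma}\|\cD(\cdot,L2^{-k})\|_{L^q(\R^n)}\Big),
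\]
with $c=c(\data)$. We fix $\theta=\theta(\data)$ so that $c\,\theta^{\gamma-t}\le\frac12(1-2^{t-\gamma})$. The coarse scales are controlled by \eqref{coarse} and \eqref{energy}, because $\omega\le2m$. Lemma \ref{tech}, Lemma \ref{layer} and \eqref{Dsum} then give
\begin{equation}\label{osum}
\|o\|_{\ell^q(\Z)}\lesssim\|F\|_{\sigma,q}.
\end{equation}

Let $2^{-k-1}\le|h|<2^{-k}$. If $x$ and $x+h$ are Lebesgue points of $u$, telescoping the averages gives
\[
|u(x+h)-u(x)|\lesssim\sum_{j\ge k-1}\big(\omega(u;x,2^{-j})+\omega(u;x+h,2^{-j})\big).
\]
Hence $|h|^{-t}\|u(\cdot+h)-u\|_{L^q}\lesssim\sum_{j\ge k-1}2^{-(j-k)t}o_j$. By Young's inequality for convolutions,
\[
\|d_su\|^q_{\sigma,q}=\int_{\R^n}\frac{\|u(\cdot+h)-u\|^q_{L^q}}{|h|^{n+tq}}\,dh\lesssim\sum_{k\in\Z}\Big(\sum_{j\ge k-1}2^{-(j-k)t}o_j\Big)^q\lesssim\|o\|^q_{\ell^q(\Z)}.
\]
Together with \eqref{osum}, this proves \eqref{goal}. \qed

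\section{Sharpness of the range}\label{s6}
The counterexamples are domains with thin spikes, as in the linear case \cite{JK}. When $sp<n-1$, we place the spikes over a Cantor set of critical dimension.

If $sp<n-1$, put $d=n-1-sp$ and define $\varrho\in(0,\frac12)$ by $2^{n-1}\varrho^d=1$. Let $E\subset[0,1]^{n-1}$ be the product of $n-1$ copies of the self-similar Cantor set of ratio $\varrho$. If $sp\ge n-1$, put $d=0$, $\varrho=\frac12$ and $E=\{0\}$. For $M\ge1$, let
\[
G_M=\{x_n>-M\dist(x',E)\},\qquad\Omega_M=G_M\cap\{|x'|<10+\sqrt n,\ x_n<10+\sqrt n\}.
\]
Then $\Omega_M$ is a bounded Lipschitz domain. It agrees with $G_M$ in $B_{10}(z)$ for each $z\in Z:=E\times\{0\}$.

Let $u$ solve $(-\Delta_p)^su=1$ in $\Omega_M$, with $u=0$ outside. It is a nonnegative supersolution. By Lemma \ref{lower}, or the strong minimum principle if $s=1$, it has a positive lower bound on each compact subset of $\Omega_M$. We write
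\[
P_r=B_{r/4}(re_n),\qquad i(z,r)=\operatorname*{ess\,inf}_{z+P_r}u .
\]

\begin{lem}\label{slow}
For every $b>\beta_0$ there are $M\ge1$, $\theta\in(0,1)$ and $c_b>0$ such that $i(z,\theta^k)\ge c_b\theta^{kb}$ for all $z\in Z$ and all integers $k\ge0$.
\end{lem}
\begin{proof}
In this proof, implicit constants depend only on $n,s$ and $p$.

\noindent\textbf{Step 1. An auxiliary problem.} For a closed set $K\subset\{x_n\le0\}$, let $w_K$ be the minimizer in
\[
e(K)=\min\big\{[w]^p_{s,p}:\ w\in W^{s,p}(\R^n),\ w=1\text{ a.e.\ in }P_1,\ w=0\text{ a.e.\ in }K\cup(\R^n\setminus B_3)\big\}.
\]
Then $0\le w_K\le1$, and $w_K$ is harmonic in $B_3\setminus(K\cup\overline{P_1})$. It is a subsolution in $\R^n\setminus\overline{P_1}$, because $(w_K-\varphi)_+$ is a competitor for every $0\le\varphi\in C_c^\infty(\R^n\setminus\overline{P_1})$. The function $w_\emptyset$ is continuous and positive in $B_3\setminus\overline{P_1}$. We use two further facts.
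\begin{enumerate}
\item[(a)] If $e(K_j)\to e(\emptyset)$, then $w_{K_j}\to w_\emptyset$ in $W^{s,p}(\R^n)$. This follows from uniform convexity, since $(w_{K_j})$ is then a minimizing sequence for $e(\emptyset)$.
\item[(b)] Let $U$ be a translate and dilate of $u$ whose domain contains $B_3\setminus K$. If $U\ge\lambda>0$ on $P_1$, then $U\ge\lambda w_K$. This follows by testing both equations with $(\lambda w_K-U)_+$.
\end{enumerate}

\noindent\textbf{Step 2. The case $sp\le n-1$.} The compact set $Y=E\times[-3,0]$ has finite Hausdorff measure of dimension $d+1=n-sp$. Hence it has zero $W^{s,p}$-capacity \cite[Theorem 5.1.9 and Section 4.4]{AH}. So for each $\epsilon>0$ there is a Lipschitz function $\zeta$, supported in $\{x_n<\frac12\}$, such that $0\le\zeta\le1$, $\zeta=1$ near $Y$ and $\|\zeta\|_{W^{s,p}(\R^n)}<\epsilon$.

Let $z\in Z$, let $r=\varrho^k$ with $k\ge0$, and let $K=r^{-1}\big((\R^n\setminus G_M)-z\big)$. By self-similarity, $K\cap B_3$ lies within distance $3/M$ of the union of at most $c(n)$ horizontal translates of $Y$. Let $\tilde\zeta$ be the maximum of the corresponding translates of $\zeta$. If $M$ is large, depending on $\epsilon$ but not on $z$ or $k$, then $\tilde\zeta=1$ on $K\cap B_3$. Thus $(1-\tilde\zeta)w_\emptyset$ is a competitor for $e(K)$.

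Since $\|\tilde\zeta\|_{W^{s,p}}\lesssim\epsilon$, dominated convergence gives $[\tilde\zeta w_\emptyset]_{s,p}\to0$ as $\epsilon\to0$. By (a), $w_K\to w_\emptyset$ in $W^{s,p}(\R^n)$ as $M\to\infty$, uniformly in $z$ and $k$.

Let $c_0=\inf_{B_{1/2}}w_\emptyset>0$ and $\theta\le\frac14$. For $M\ge M(\theta)$ we then have $w_K\ge c_0/2$ on at least half of $P_\theta$. The function $w_K$ is harmonic in $B_\theta(\theta e_n)$. By Lemma \ref{lower}, or by Harnack's inequality if $s=1$, we get $w_K\ge c_1$ on $P_\theta$, where $c_1>0$ is independent of $\theta$.

We choose $\theta$ to be a power of $\varrho$ with $\theta^b\le c_1$, and then $M=M(\theta)$. Applying (b) to $U=u(z+r\,\cdot)$ gives $i(z,\theta r)\ge\theta^bi(z,r)$. The claim follows by iteration, since $\inf_{z\in Z}i(z,1)>0$.

\noindent\textbf{Step 3. The case $sp>n-1$, $s<1$.} Here $Z=\{0\}$ and $G_M=\Gamma_M$. We push a thin cone into $B_3$ in small steps, and select a step at which the energy increases at a definite rate. For a large integer $N$, put $h=3/N$ and
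\[
a_j=-3+jh,\qquad z_j=a_je_n,\qquad K_j=\{x_n\le a_j-2^j|x'|\}\qquad(0\le j\le N).
\]
The set $K_0$ misses $B_3$, so $e(K_0)=e(\emptyset)$. The segment $I=\{0\}\times[-2,-1]$ lies in the interior of $K_N$. Since $sp>n-1$, the trace operator $W^{s,p}(\R^n)\to L^p(I)$ is continuous. The trace of $w_{K_N}$ is zero, while that of $w_\emptyset$ is positive. By (a), $e(K_N)-e(K_0)\gtrsim1$ uniformly in $N$. Consequently, there is $j<N$ with
\begin{equation}\label{rate}
e(K_{j+1})-e(K_j)\gtrsim h .
\end{equation}

If $x\in K_{j+1}\setminus K_j$, then $2^j|x'|<h$ and $|x_n-a_j|\le h$. So $K_{j+1}\subset K_j\cup B_{2h}(z_j)$. Let $w=w_{K_j}$ and $T=T(w;z_j,h)$. Take $\eta\in C_c^\infty(B_{3h}(z_j))$ with $0\le\eta\le1$, $\eta=1$ on $B_{2h}(z_j)$ and $|\nabla\eta|\lesssim h^{-1}$. For small $h$, the function $(1-\eta)w$ is a competitor for $e(K_{j+1})$, and $w$ is a subsolution in $B_{16h}(z_j)$. By Lemma \ref{known}(1),(2),
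\[
\sup_{B_{8h}(z_j)}w+h^{s-\frac np}[w]_{W^{s,p}(B_{4h}(z_j))}\lesssim T .
\]
We split the next integral into the part over $B_{4h}(z_j)\times B_{4h}(z_j)$, where we use H\"older's inequality, and the remaining part, where we use the definition of $T$. This gives
\[
e(K_{j+1})-e(K_j)\lesssim\int_X|d_sw|^{p-1}|d_s(\eta w)|+|d_s(\eta w)|^p\,d\mu\lesssim h^{n-sp}T^p .
\]
Comparing with \eqref{rate}, we find $T\gtrsim h^{\beta_0}$. As $w$ is harmonic in $B_h(z_j+he_n)$, Lemma \ref{lower} yields
\begin{equation}\label{wlow}
w\gtrsim h^{\beta_0}\quad\text{on }z_j+P_h .
\end{equation}

Now take $M=2^j$ and $0<r\le1$. The domain of $U(x)=u(r(x-z_j))$ contains $B_3\setminus K_j$. Put $r'=(1-a_j)r\in[r,4r]$. Lemma \ref{lower} in the ball $B_{r'}(r'e_n)\subset\Omega_M$ shows that $u\gtrsim i(0,r)$ on $B_{r/4}(r'e_n)$. In other words, $U\gtrsim i(0,r)$ on $P_1$. By (b) and \eqref{wlow},
\[
i(0,hr)\ge c_2h^{\beta_0}\,i(0,r),
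\]
where $c_2>0$ is independent of $N$, $j$ and $r$. We fix $N$ so large that $c_2h^{\beta_0}\ge h^b$, take $\theta=h$, and iterate.

\noindent\textbf{Step 4. The case $p>n-1$, $s=1$.} By Lemma \ref{known1}(2), there is $\alpha\in(\frac\pi2,\pi)$ with $\lambda(\alpha)<b$. Take $M$ so large that $\overline{\mathcal C_\alpha}\setminus\{0\}\subset\Gamma_M$. Then $u$ has a positive lower bound on $\overline{\mathcal C_\alpha}\cap\partial B_1$. By comparison, $u$ dominates a positive multiple of $U_\alpha$ in $\mathcal C_\alpha\cap B_1$. The claim follows with $\theta=\frac12$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2}.} In all cases, \eqref{tstar} can be written as $t_*(q)=\frac{n-d}q+\beta_0$. Since $t>t_*(q)$, there is $b>\beta_0$ with $tq>n-d+bq$. Take $M$ and $\theta$ from Lemma \ref{slow}, and let $r=\theta^k$. The constants below are independent of $k$.

The set $Z$ contains $\gtrsim r^{-d}$ points $z$ for which the balls $B_{2r}(z)$ are disjoint. In each of these balls, $u\gtrsim r^b$ on $z+P_r$, while $u=0$ on the cone $z+\{x_n<-M|x'|\}$. Both sets occupy a fixed fraction of the ball, so $\omega(u;z,2r)\gtrsim r^b$. By Poincar\'e's inequality,
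\[
[u]^q_{W^{t,q}(\R^n)}\ge\sum_z[u]^q_{W^{t,q}(B_{2r}(z))}\gtrsim r^{-d}\,r^{n-tq}\,r^{bq}.
\]
The right-hand side tends to infinity as $k\to\infty$. Hence $u\notin W^{t,q}(\R^n)$. \qed

\end{document}
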